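# A Dichotomy for the Dynamic Approximation of Constraint Satisfaction Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the constraint satisfaction problems whose optimum can be approximated while constraints are inserted and deleted. Fix a finite constraint language, and consider the minimum number of violated constraints in an instance with at most $N$ constraints.

1. If the core of the language has a *Pixley polymorphism*, a deterministic algorithm maintains an $N^{o(1)}$-approximate solution in $N^{o(1)}$ amortized update time.
2. For every other language, any finite approximation ratio with $N^{o(1)}$ update time would give an almost-linear time algorithm for triangle detection.

To our knowledge, the algorithm is the first with subpolynomial ratio and update time even for Min UnCut. It also covers unique games over a fixed alphabet and two-variable linear equations modulo any fixed integer.

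Our main tool is a dynamic *tree sparsifier for permutation constraints*. It rests on an expander decomposition in which every cluster accepts each value either exactly or only at a large cost.

## 1 Introduction

Constraint satisfaction problems (CSPs) are one of the few settings in which we can hope to draw the whole border between easy and hard. Complete classifications are known for deciding satisfiability [Bul17, Zhu20], for satisfying almost all constraints of an almost satisfiable instance [BK16], and for approximating Boolean problems [KSTW01]. Much less is known when the instance changes over time.

Bipartiteness is a good example. It can be maintained in polylogarithmic time per edge update [HK99]. But once the graph has an odd cycle, such an algorithm does not tell us whether one edge or a million edges must be removed. Computing this number is the Min UnCut problem. It has a static $O(\sqrt{\log n})$-approximation [ACMM05], and it is NP-hard to approximate within any constant [Ope26]. We ask for which constraint languages the number of violated constraints can be approximated without solving the instance again after each update.

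In this paper we answer this question for all finite languages, in the regime where both the ratio and the update time are subpolynomial. The hardness half of the answer assumes that triangle detection has no almost-linear time algorithm. The algorithmic half is unconditional and is our main contribution.

### 1.1 Our Results: The Dichotomy

A *language* $\Gamma$ is a finite set of relations on a finite set $A$. An *instance* $I$ is a multiset of constraints, each of which applies a relation of $\Gamma$ to a tuple of variables. We write $\mathrm{cost}_I(z)$ for the number of constraints violated by an assignment $z$, and $\mathrm{opt}(I)$ for its minimum. A *dynamic instance* starts empty, undergoes insertions and deletions of single constraints, and never has more than $N$ constraints. We use $\hat O(\cdot)$ to hide a factor of $2^{O(\log^{0.975}N)}=N^{o(1)}$. Hidden constants depend on $\Gamma$.

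A *polymorphism* is an operation on $A$ that preserves every relation of $\Gamma$ when applied coordinatewise. The *core* of $\Gamma$ is its restriction to the image of a unary polymorphism $e$ with $e\circ e=e$ whose image is as small as possible. Passing to the core does not change $\mathrm{opt}$. A ternary operation $p$ is a *Pixley operation* if
$$p(x,y,y)=p(x,y,x)=p(y,y,x)=x .$$
A language has a Pixley polymorphism exactly when it has both a Mal'tsev and a majority polymorphism [Pix63].

**Theorem 1.1.** *Suppose that the core of $\Gamma$ has a Pixley polymorphism. There is a deterministic algorithm that, given a dynamic instance $I$, maintains a number $E$ and an implicit assignment $z$ with*
$$\mathrm{opt}(I)\le \mathrm{cost}_I(z)\le E\le \hat O(1)\cdot \mathrm{opt}(I)$$
*in $\hat O(1)$ amortized update time. It returns $z(x)$ for any given variable $x$ in $\hat O(1)$ time.*

For the converse, recall the OuMv problem. We are given an $n\times n$ Boolean matrix $M$, and must answer $n$ online queries of the form $u^{\top}Mv$.

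**Theorem 1.2.** *Suppose that the core of $\Gamma$ has no Pixley polymorphism, and that some algorithm maintains whether $\mathrm{opt}(I)=0$ in amortized time $T(N)$ per update and query. The algorithm may be randomized and may assume an oblivious adversary. Then triangle detection on $m$-edge graphs can be solved in randomized time $\tilde O(m\cdot T(O(m)))$, and OuMv in randomized total time $\tilde O(n^2\cdot T(O(n^2)))$.*

Any finite approximation ratio decides whether $\mathrm{opt}(I)=0$, so we obtain a dichotomy.

**Corollary 1.3.** *Assume that triangle detection has no randomized $m^{1+o(1)}$-time algorithm, or that OuMv has no randomized $n^{2+o(1)}$-time algorithm. Then $\Gamma$ admits an $N^{o(1)}$-approximation with $N^{o(1)}$ update time if and only if its core has a Pixley polymorphism.*

The first assumption is essentially the triangle conjecture of [AV14]. The algorithm of [AYZ97] would take $m^{4/3}$ time even if the matrix multiplication exponent were $2$. The second assumption is much weaker than the OMv conjecture [HKNS15].

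**Tree Sparsifiers for Gain Graphs.** Theorem 1.1 rests on the following notion. Fix a finite set $Q$ and a group $\Pi$ of permutations of $Q$. A *gain graph* is a multigraph, with loops allowed, in which each edge $(u,v)$ has a label $g\in\Pi$ and stands for the constraint $v=g(u)$. For a subgroup $K$, let $\mathrm{Fix}(K)$ be the set of values fixed by all elements of $K$.

A *constraint forest* of height $h$ is an instance whose variables, called *nodes*, lie in layers $0,\dots,h$. It has two kinds of constraints.

- A node $x$ may have one parent $p(x)$ in a higher layer. It then has some number $w_x$ of copies of a *tree constraint* $x=g_x(p(x))$, where $g_x\in\Pi$.
- A node $x$ may carry copies of an *anchor* $x\in \mathrm{Fix}(K)$.

Such a forest $F$ is a *tree sparsifier* of $G$ with *quality* $q$ if the vertices of $G$ lie in layer $0$ and the following hold.

1. Every assignment $y$ of $F$ satisfies $\mathrm{cost}_G(y)\le \mathrm{cost}_F(y)$.
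2. Every assignment $z$ of layer $0$ extends to an assignment $y$ of $F$ with $\mathrm{cost}_F(y)\le q\cdot\mathrm{cost}_G(z)$.

**Theorem 1.4.** *There is a deterministic algorithm that, given a dynamic gain graph with at most $N$ edges, explicitly maintains a tree sparsifier with quality $\hat O(1)$, height $O(\log^{0.075}N)$ and $O(N)$ constraints. The layer of a node never changes. Each update takes $\hat O(1)$ amortized time and causes $\hat O(1)$ amortized insertions and deletions of constraints in the sparsifier.*

### 1.2 Applications

To apply Theorem 1.1, it suffices to exhibit one operation. The table gives two.

| Problems | Pixley polymorphism $p(x,y,z)$ |
|---|---|
| Min UnCut, frustration index of signed graphs, feedback edge set over a fixed group, unique games over a fixed alphabet with unary constraints | $z$ if $x=y$, and $x$ otherwise |
| Equations $ax+by=c$ over $\mathbb Z_{r^k}$, for a prime $r$ | $z$ if $\nu(x-y)>\nu(y-z)$, and $x$ otherwise |

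The first operation preserves all unary relations and all graphs of permutations. In the second row, $\nu(x)$ is the largest $i\le k$ such that $r^i$ divides $x$. This operation commutes with every map $x\mapsto ax+c$. Indeed, such a map can change the outcome of the comparison only when it sends $x,y,z$ to the same value. So the operation preserves every two-variable equation, and the Chinese remainder theorem extends this to every modulus.

**Corollary 1.5.** *Each problem in the table, and the problem of violating the fewest two-variable linear equations over a fixed ring $\mathbb Z_q$, has a deterministic fully dynamic $N^{o(1)}$-approximation with $N^{o(1)}$ amortized update time.*

In contrast, 2-SAT, Horn-SAT and three-variable linear equations fall under Theorem 1.2.

### 1.3 Comparison of Techniques

Goranci, Räcke, Saranurak and Tan [GRST21] maintain tree sparsifiers for cuts. We use their boundary-linked expander decomposition as a black box. We also use their accounting, in which the inverse of the conductance is lost only once and a much smaller factor is lost per level. Their dynamic hierarchy does not carry labels, so we build a different one from expander pruning [SW19]. The nested rebuilding in Section 5.2 is standard; see [CGH+20] and the capacitated tree cut sparsifiers of [BCK+24]. Expander decompositions were applied to static unique games by Trevisan [Tre05].

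On the algebraic side, Dalmau and Larose [DL08] showed that satisfiability for Pixley languages is expressible in symmetric Datalog, and hence reduces to undirected connectivity. That result concerns static instances and does not count violations. Dabrowski et al. [DJO+24] give parameterized approximations for two-variable equations over rings by descending along a chain of ideals. Section 6 descends in a similar way, through subalgebras and quotients.

The two obstructions behind Theorem 1.2 are familiar from static classifications [BD07, LVZ09], and our reductions follow the pattern of [AV14, HKNS15]. Berkholz, Keppeler and Schweikardt [BKS17] prove a dynamic dichotomy for the opposite setting, where the conjunctive query is fixed and the relations change.

## 2 Technical Overview

### 2.1 Permutation Constraints

It is tempting to apply a tree cut sparsifier to the label-extended graph. This leaves a multicut problem with one terminal pair per variable. Even testing whether one of many given pairs is connected contains the hard problem of Section 7. We therefore keep the labels and contract the constraint graph itself.

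**Special Case: Expanders.** Consider Min UnCut on an expander. If the graph is bipartite, every good assignment is close to one of its two colorings, so we may contract the graph to one variable. If it is far from bipartite, all assignments are expensive, so we may contract it and pay through an anchor that cannot be satisfied. The difficult graphs are those in between. Section 4 removes this case by cutting a few more edges. Afterwards, each value either satisfies all edges of a cluster or violates many of them.

**General Case.** We contract the clusters and repeat. Let $\phi$ be the conductance, and let $\gamma\ll1/\phi$ be the overhead of the decomposition. One violated edge can force us to violate about $1/\phi$ tree constraints, but it creates only $\gamma^{O(1)}$ violated edges on the next level. Only the second factor is multiplied from level to level.

**Updates.** We never repair the hierarchy. Damaged nodes are detached, and their edges move to a separate graph on the roots. The same accounting shows that this graph has $kN^{o(1)}$ edges after $k$ updates. We handle it recursively and rebuild periodically.

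### 2.2 Pixley Languages

Let $Q$ be a largest domain in the instance. If $Q$ embeds into a product of smaller domains, we split its variables. Otherwise, every constraint on a $Q$-variable is essentially an automorphism of $Q$, or confines the variable to a subalgebra, or sees only one fixed quotient of $Q$.

The automorphisms form a gain graph, which we replace by its tree sparsifier. We then remove the forest one layer at a time, replacing each node by a constant number of variables with smaller domains. Each layer costs a constant factor. This is affordable because the height is $o(\log N)$.

## 3 Preliminaries

Logarithms are to base $2$, and $N$ exceeds a sufficiently large constant. We fix
$$\gamma=2^{\lceil\log^{0.9}N\rceil},\qquad \phi=2^{-\lceil\log^{0.95}N\rceil},\qquad \eta=\frac1{\gamma^{2}},\qquad \beta=\frac1{\gamma\phi}.$$
A loop contributes $2$ to the degree of its vertex. For vertex weights $\omega$, we put $\omega(D)=\sum_{v\in D}\omega(v)$. A graph on $W$ is an *$\omega$-expander* if, for every $D\subseteq W$, at least $\min\{\omega(D),\omega(W\setminus D)\}$ edges join $D$ to $W\setminus D$.

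We use three known deterministic algorithms. All sizes and weights in them are polynomial in $N$.

**Lemma 3.1** ([LS21, Corollary 2.5], with $r=\lceil\log^{0.2}N\rceil$). *Given an $m$-edge graph on $W$, integer weights $d\ge1$ and $\varepsilon\in(0,1]$, we can partition $W$ in $O((m+|W|)\gamma)$ time so that at most $\varepsilon\, d(W)$ edges join different parts and every part induces an $(\varepsilon/\gamma)d$-expander.*

Our algorithms will declare some edges *cut*. Let $b(v)$ be the current number of ends of cut edges at $v$, and let
$$d(v)=\deg(v)+\beta\, b(v).$$
Here $\deg$ counts both cut and uncut edges. The *internal* edges of a vertex set are the uncut edges with both ends in it.

**Lemma 3.2** ([GRST21, Theorem 4.5 and Corollary 8.4]). *Let $U$ be a set of non-isolated vertices such that all edges leaving $U$ are cut. In time $d(U)\phi^{-O(1)}$, we can partition $U$ and cut the edges between the parts so that $d(U)$ grows by at most a constant factor, and the internal edges of every part form a $\phi d$-expander for the new weights $d$.*

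*Derivation.* Redirect both ends of every cut edge to a dummy vertex outside $U$, and run the cited algorithm with parameters $3/\gamma$ and $3\phi$. It returns parts $U_i$ and numbers $\phi_i\ge3\phi$ such that:

- the parts have $O(b(U)+\gamma\phi\deg(U))$ boundary edges in total;
- $U_i$ has conductance at least $\phi_i$ after adding $\lceil 3/(\gamma\phi_i)\rceil$ loops for each boundary edge.

The first property bounds the growth of $d(U)$, because $\beta\gamma\phi=1$. In the second, $\phi_i$ times the volume of $v$ is at least $\max\{\frac32\phi\deg(v),\,3b(v)/\gamma\}\ge\phi\, d(v)$. ∎

**Lemma 3.3** (Pruning, [SW19, Theorem 1.3]). *Let a graph on $W$ be a $\phi d$-expander, where $d(v)$ is a positive integer that is at least the degree of $v$. After $O(d(W))$ preprocessing time, we can process up to $\phi\, d(W)/20$ edge deletions in $O(\phi^{-2}\log N)$ amortized time each, and maintain a growing set $P\subseteq W$. After $r$ deletions:*

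1. *$d(P)\le16r/\phi$;*
2. *at most $4r$ surviving edges join $P$ to $W\setminus P$;*
3. *the surviving edges inside $W\setminus P$ form a $(\phi/12)d$-expander.*

This is the cited theorem applied after adding $d(v)$ loops at every vertex $v$, which gives conductance at least $\phi/2$.

**Gauges and Covers.** Consider a connected gain graph on $W$. A *gauge* is a choice of $\sigma_v\in\Pi$ for each $v\in W$. Substituting $z(v)=\sigma_v(z'(v))$ changes the label $g$ of an edge $(u,v)$ to $g'=\sigma_v^{-1}g\sigma_u$. We choose the gauge so that the edges of some spanning tree get the identity label, and we let $K$ be the group generated by the new labels.

Up to conjugation, $K$ is the group of labels of closed walks at any one vertex. We call $|K|$ the *order* of the gain graph. The order of a connected subgraph divides $|K|$.

The *cover* has vertex set $W\times K$. An edge $(u,v)$ with new label $g'$ has the $|K|$ *lifts* $\{(u,kg'),(v,k)\}$ for $k\in K$. We use two standard facts.

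- The lifts of a connected subgraph of order $|K|$ form a connected graph.
- If we color $(v,k)$ with $k(z'(v))$, then the lifts of satisfied edges are monochromatic.

We give $(v,k)$ the weight $d(v)$.

## 4 Expander Decomposition for Gain Graphs

This section constructs the clusters that we will contract, and shows that their key property survives edge deletions.

**Theorem 4.1.** *Given a gain graph with $m\le N$ edges, in time $m\phi^{-O(1)}$ we can cut at most $\sqrt\phi\, m$ edges and partition the non-isolated vertices into* clusters. *All edges between clusters are cut, the total weight $d$ is at most $\gamma m$, and every cluster $W$ satisfies the following.*

1. *Its internal edges form a $\phi d$-expander.*
2. *The cover of its internal edges contains an induced $\eta\phi d$-expander that has at least $3/4$ of the weight of the cover.*

### 4.1 The Algorithm

We start with no cut edges and call the following procedure on the set of non-isolated vertices.

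**Decompose$(U)$.** Apply Lemma 3.2 to $U$. Then treat each resulting part $W$ as follows.

1. Compute a gauge, the group $K$ and the cover for the internal edges of $W$. These edges form a connected graph, since they form an expander.
2. Apply Lemma 3.1 to the cover with $\varepsilon=\phi/\gamma$.
3. If some part of the cover has at least $3/4$ of its weight, output $W$ as a cluster.
4. Otherwise, cut every edge that has a lift joining different parts of the cover. Call Decompose on each connected component of the remaining internal edges of $W$.

### 4.2 The Analysis

Properties 1 and 2 hold when a cluster is output, and no edge at the cluster is cut later. It remains to bound the total weight.

**Claim 4.2.** *The recursion has depth $O(\log^{0.1}N)$, and the total weight grows by at most a constant factor per level of recursion.*

*Proof.* Consider a part $W$ that reaches Step 4, and let $d$ denote the weights before that step. The step cuts at most $\phi|\Pi|d(W)/\gamma$ edges. This adds at most $2\beta\phi|\Pi|d(W)/\gamma\le 2|\Pi|d(W)/\gamma$ weight. Together with Lemma 3.2, this proves the second statement.

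Let $U'$ be a component in Step 4 that has the same order as $W$. Its lifts are connected and none of them joins different parts of the cover. So $U'\times K$ lies in one part, and $d(U')<\frac34d(W)$. All internal edges between $U'$ and $W\setminus U'$ were cut in Step 4. Since $W$ was a $\phi d$-expander,
$$\min\{d(U'),\,d(W\setminus U')\}\le|\Pi|\,d(W)/\gamma .$$
The second term exceeds $d(W)/4$, so the minimum is $d(U')$. Hence every part that Decompose$(U')$ obtains from Lemma 3.2 has weight $O(d(W)/\gamma)$.

Now follow a chain of nested parts. In at most $\log|\Pi|$ steps the order drops, and then the weight grows by at most a constant factor. In every other step the weight falls by a factor of $\Omega(\gamma)$. The weight starts at $O(N)$ and is always at least $1$, so the chain has length $O(\log N/\log\gamma)$. ∎

The initial weight is $2m$, so the final weight is at most $2^{O(\log^{0.1}N)}m\le\gamma m$. The number of cut edges is therefore at most $\gamma m/\beta=\gamma^2\phi m\le\sqrt\phi\,m$. Each level of recursion takes $m\phi^{-O(1)}$ time. This proves Theorem 4.1. ∎

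### 4.3 Clusters under Deletions

For a cluster $W$, let $K_W$ be its group and put $k_W=\eta\phi\, d(W)/200$.

**Lemma 4.3.** *Run Lemma 3.3 on the internal edges of $W$ for $r\le k_W$ deletions, and let $P$ be the pruned set. Let $z'$ be an assignment of $W\setminus P$, in the gauge of $W$, that violates $s$ surviving internal edges. Then there is a value $a\in Q$ such that:*

1. *the set $D=\{v\in W\setminus P: z'(v)\ne a\}$ has weight $d(D)=O(s/(\eta\phi))$;*
2. *either $a\in\mathrm{Fix}(K_W)$, or $d(W)=O(s/(\eta\phi))$.*

*Proof.* If $s\ge k_W$, then $d(W)\le200s/(\eta\phi)$ and any value works. So assume $s<k_W$. Write $K=K_W$, and let $\tau=|K|d(W)$ be the weight of the cover.

Color $(v,k)$ with $k(z'(v))$ if $v\notin P$, and with a new color $\bot$ if $v\in P$. A bichromatic edge is a lift of a violated edge, of a deleted edge, or of a surviving edge that leaves $P$. So the number of bichromatic edges is at most
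$$|K|(s+r+4r)<6|K|k_W<\eta\phi\tau/8 .$$

Suppose that every color has weight at most $5\tau/8$. Let $X$ be the expander from Property 2, which has weight at least $3\tau/4$. We can split the colors into two groups that each have weight at least $\tau/8$ in $X$. To do so, take one color of weight at least $\tau/8$ in $X$ if there is one, and otherwise add colors until their weight in $X$ first reaches $\tau/8$. At least $\eta\phi\tau/8$ edges join the two groups, a contradiction.

So some color $a$ has weight greater than $5\tau/8$. It is not $\bot$, because $d(P)\le16r/\phi\le d(W)/2$. If $a\notin\mathrm{Fix}(K)$, then for each $v$ at most half of the elements $k\in K$ satisfy $k(z'(v))=a$, and the color would have weight at most $\tau/2$. Hence $a\in\mathrm{Fix}(K)$.

It follows that $(v,k)$ has color $a$ exactly when $z'(v)=a$. Thus $D$ is the lighter side of a cut of $W\setminus P$. All labels are permutations that fix $a$, so every surviving edge across this cut is violated. Lemma 3.3 now gives $s\ge(\phi/12)d(D)$. ∎

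## 5 Fully Dynamic Tree Sparsifier

We now prove Theorem 1.4. It follows from a data structure that handles a short sequence of updates at the price of leaving a small graph unsparsified.

**Lemma 5.1** (Main Lemma). *There are $\Lambda=2^{O(\log^{0.95}N)}$ and $t=O(\log^{0.05}N)$ for which the following holds. A gain graph $G$ with $m\le N$ edges can be preprocessed in $O(m\Lambda)$ time, and $k\le N$ updates can then be processed in $O(k\Lambda)$ total time. The algorithm maintains a constraint forest $F$ of height $t$, with the vertices of $G$ in layer $0$, and a gain graph $G^+$ on the roots of $F$, such that:*

1. *every assignment $y$ satisfies $\mathrm{cost}_G(y)\le\mathrm{cost}_F(y)+\mathrm{cost}_{G^+}(y)$;*
2. *every assignment $z$ of layer $0$ extends to some $y$ with $\mathrm{cost}_F(y)+\mathrm{cost}_{G^+}(y)\le\Lambda\,\mathrm{cost}_G(z)$;*
3. *$F$ starts with $O(m)$ constraints and only loses constraints, so a root remains a root;*
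4. *$G^+$ starts empty and undergoes at most $k\Lambda$ updates.*

### 5.1 Proof of the Main Lemma

**The Initial Hierarchy.** Let $H_0$ be the initial graph. Given $H_i$, we apply Theorem 4.1 and create a node $c_W$ of level $i+1$ for each cluster $W$. A cut edge $(u,v)$ with label $g$ becomes an edge of $H_{i+1}$ with label $\sigma_v^{-1}g\sigma_u$, between the nodes of the clusters of $u$ and $v$.

The number of edges shrinks by a factor $\sqrt\phi$ per level, so $H_t$ has no edges for some $t=O(\log^{0.05}N)$. Each initial edge is internal to exactly one cluster, which we call its *home*. It appears in $H_0,\dots,H_i$, where $i$ is the level of its home. For a node $v$ of level $i$, the quantities $\deg(v)$, $b(v)$ and $d(v)$ refer to $H_i$ and never change.

The layers of $F$ are the levels. Every $v\in W$ gets the parent $c_W$ and $2\deg(v)$ copies of the constraint $v=\sigma_v(c_W)$. The node $c_W$ gets one copy of the anchor $c_W\in\mathrm{Fix}(K_W)$ for each internal edge of $W$. All other nodes are roots, as are the vertices that first appear later. We initialize Lemma 3.3 on every cluster $W$ and call its pruned set $P_W$.

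**The Update Algorithm.** Each edge of $G$ is *regular* or *loose*. Initial edges start regular, and inserted edges are loose. To delete a regular edge, we first make it loose.

Every cluster has a counter $r_W$, initially $0$. The *load* $\ell(v)$ of a node $v$ is the sum of two terms, both taken over the subtree of $v$ in the initial forest:

- the number of ends of edges that have ever been inserted at vertices of the subtree;
- $6\sum r_W$, over the clusters $W$ with $c_W$ in the subtree.

After each update we apply the following rules until neither applies.

- **Report.** Suppose that a regular edge becomes loose, its home $W$ is not dissolved, and neither of its ends in $W$ lies in $P_W$. We increase $r_W$ by one. If still $r_W\le k_W$, we pass the deletion to the pruning algorithm of $W$. Otherwise we *dissolve* $W$ and remove its anchors.
- **Detach.** Let $v\in W$ be a non-root of level $i$. We detach $v$ if (a) $v\in P_W$, or (b) $W$ is dissolved, or (c) $\ell(v)>\deg(v)$. This removes the tree constraints from $v$ to its parent, and makes every regular edge at $v$ in $H_i$ loose.

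Two invariants follow. First, the ends of a regular edge, in all graphs $H_i$ that contain it, are non-roots. Second, for an undissolved cluster $W$, the regular edges with home $W$ are exactly the surviving edges inside $W\setminus P_W$.

Define a gain graph $G_i$ as follows. It contains all loose edges, and the regular edges whose home has level at least $i$. Each end is moved to its highest current ancestor of level at most $i$, and the label is composed with the labels of the tree constraints along the way. Then $G_0=G$. We set $G^+=G_t$, which consists of the loose edges moved to the roots. Property 3 is immediate.

**Claim 5.2.** *A non-root $v$ of level $i$ has degree at most $2\deg(v)$ in $G_i$.*

*Proof.* The initial edges that appear in $H_i$ contribute at most $\deg(v)$. The inserted edges are counted by the first term of $\ell(v)$.

Any other edge at $v$ is a loose initial edge whose home $W$ has $c_W$ in the subtree of $v$. The relevant end in $W$ is a non-root, so $W$ is not dissolved and this end is outside $P_W$. Hence the edge was reported, or it is a surviving edge that leaves $P_W$. These two cases account for at most $2r_W+4r_W$ ends.

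The degree is thus at most $\deg(v)+\ell(v)$, and $\ell(v)\le\deg(v)$ by rule (c). ∎

**Quality.** For an assignment $y$, let $g_i=\mathrm{cost}_{G_i}(y)$. Let $f_i$ count the violated tree constraints from level $i$ to level $i+1$, together with the violated anchors on level $i+1$. Call a non-root of level $i$ *dissenting* if its tree constraint is violated. By Claim 5.2, the number of edges of $G_i$ at dissenting nodes is at most the number of violated tree constraints counted in $f_i$.

Consider a violated edge of $G_i$ with no dissenting end. If it is regular with home $W$ of level $i$, then its label in the gauge of $W$ moves $y(c_W)$, so the anchors of $c_W$ are violated. There is one such anchor for each internal edge of $W$. Otherwise the edge belongs to $G_{i+1}$ and is violated there. Hence $g_i\le f_i+g_{i+1}$, and summing over $i$ gives Property 1.

For Property 2, we extend $z$ level by level. For an undissolved cluster $W$, let $y(c_W)$ be the value from Lemma 4.3. For a dissolved cluster we choose any value. Let $s_i$ be the number of violated *regular* edges of $G_i$, and let $D_i$ be the set of dissenting nodes of level $i$. Summing Lemma 4.3 over the clusters of level $i$ gives
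$$d(D_i)=O\!\left(\frac{s_i}{\eta\phi}\right),\qquad f_i=O\!\left(\frac{s_i}{\eta\phi}\right).$$

A violated edge of $G_{i+1}$ is violated in $G_i$ or has an end in $D_i$. In particular, $g_{i+1}\le g_i+f_i$. The regular edges of $G_{i+1}$ are cut edges of $H_i$, so
$$s_{i+1}\le s_i+b(D_i)\le s_i+d(D_i)/\beta=O(\gamma^3)\,s_i .$$
Since $s_0\le g_0$, we conclude that
$$\sum_i f_i+g_t\le g_0+2\sum_i f_i\le \frac{O(\gamma^3)^{t}}{\eta\phi}\,g_0\le\Lambda g_0 .$$

**Recourse.** Let $R_i$ be the sum of $r_W$ over the clusters of level $i$, after $k$ updates. The total load on level $i$ is at most
$$L_i=2k+6\sum_{j<i}R_j .$$
So the nodes of level $i$ that were detached by rule (c) have total degree at most $L_i$.

An undissolved cluster has $d(P_W)\le16r_W/\phi$, and a dissolved cluster has $d(W)\le200r_W/(\eta\phi)$. So the nodes of level $i$ that were detached by rule (a) or (b) have total weight at most $200R_i/(\eta\phi)$. Dividing by $\beta$, they are incident to at most $200\gamma^3R_i$ cut edges.

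Internal edges of $W$ that become loose because a node of $W$ is detached by rule (a) or (b) are not reported. Every report on level $i$ is therefore caused by a deletion in $G$, by rule (c) on a level $j\le i$, or by rule (a) or (b) on a level $j<i$. Thus
$$R_i\le k+\sum_{j\le i}L_j+200\gamma^3\sum_{j<i}R_j\le\gamma^4\Big(k+\sum_{j<i}R_j\Big).$$
By induction, $R_i\le k(1+\gamma^4)^{i+1}=k\cdot2^{O(\log^{0.95}N)}$.

It follows that the total degree of all detached nodes, and hence the number of edges that are ever loose, is $k\cdot2^{O(\log^{0.95}N)}$. The root above an end of a loose edge only moves down, so it changes at most $t$ times. This proves Property 4.

**Running Time.** Every node stores the ends of loose edges in its initial subtree, and we scan this list once, when the node is detached. Each end lies in at most $t+1$ lists. An insertion or a report changes $O(t)$ loads. The remaining work is pruning, and the removal of edges and constraints that we have already counted. Choosing $\Lambda$ large enough completes the proof of Lemma 5.1. ∎

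### 5.2 Proof of Theorem 1.4

Let $B=2^{\lceil\log^{0.975}N\rceil}$ and $M_j=N(\Lambda/B)^j$. Let $L=O(\log^{0.025}N)$ be the first index with $M_L<1$.

Put $G^0=G$. For $j<L$, we run an instance $\mathcal D_j$ of Lemma 5.1 on $G^j$. It maintains a forest $F^j$ and a graph $G^{j+1}$ on the roots of $F^j$. Whenever the number of updates to $G^j$ since the last rebuild would exceed $M_j/B$, we rebuild $\mathcal D_j$ on the updated graph. This empties $G^{j+1}$, and we restart all later instances on empty graphs.

By Property 4, $G^j$ always has at most $M_j$ edges. In particular, $G^L$ has no edges.

Let $F$ be the union of the forests $F^j$, where a node created on level $i\ge1$ of $\mathcal D_j$ is placed in layer $jt+i$. Only roots of $F^j$ ever appear in $G^{j+1}$, and they remain roots until the later instances are restarted. So every node has at most one parent, and $F$ is a constraint forest of height $Lt=O(\log^{0.075}N)$. It has $O(\sum_jM_j)=O(N)$ constraints.

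Applying Properties 1 and 2 for $j=0,\dots,L-1$ shows that $F$ is a tree sparsifier of $G$ with quality $\Lambda^L=\hat O(1)$.

Finally, $k$ updates to $G$ cause at most $k\Lambda^j$ updates to $G^j$. A rebuild of $\mathcal D_j$ takes $O(M_j\Lambda)$ time, including the restart of later instances, and is charged to more than $M_j/B$ updates to $G^j$. The amortized time and the amortized number of changes to $F$ are therefore $O(L\Lambda^{L}B)=\hat O(1)$. ∎

## 6 From Tree Sparsifiers to Pixley Languages

In this section we prove Theorem 1.1. We replace $\Gamma$ by its core, so that $\Gamma$ itself has a Pixley polymorphism.

A *sort* is a finite nonempty set with a Pixley operation. Nonempty subalgebras and quotients of sorts are again sorts. We allow instances in which every variable has its own sort, and every relation is a possibly empty subalgebra of the product of the sorts in its scope. We identify isomorphic sorts.

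List the sorts with at most $|A|$ elements as $Q_1,\dots,Q_n$, by nondecreasing size. Here $n$ is a constant and $|Q_1|=1$. Let $\mathcal C_i$ be the class of instances that have only unary and binary constraints and use only the sorts $Q_1,\dots,Q_i$.

**Definition 6.1.** A *reduction* deterministically maintains an instance $I'$ from a dynamic instance $I$ so that the following hold.

1. $I'$ has $\hat O(N)$ constraints. Each update to $I$ takes $\hat O(1)$ amortized time and causes $\hat O(1)$ amortized updates to $I'$.
2. $\mathrm{opt}(I')\le\hat O(1)\cdot\mathrm{opt}(I)$.
3. Every assignment $y$ of $I'$ decodes to an assignment $z$ of $I$ with $\mathrm{cost}_I(z)\le\hat O(1)\cdot\mathrm{cost}_{I'}(y)$. Each value $z(x)$ can be computed with $\hat O(1)$ time and look-ups of $y$.

A constant number of reductions compose to a reduction.

Our first reduction removes large arities. The operation $p(x,p(x,y,z),z)$ is a majority operation, so every relation is the conjunction of its binary projections [BP75]. Replacing each constraint of bounded arity by these projections changes all costs by at most a constant factor. We call this *binarization*. A binary constraint on a repeated variable is treated as a unary constraint.

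**Lemma 6.2.** *For every $i\ge2$, there is a reduction from $\mathcal C_i$ to $\mathcal C_{i-1}$.*

*Proof of Theorem 1.1.* Binarize, and apply Lemma 6.2 until the instance lies in $\mathcal C_1$. This instance has only one assignment. Its cost is the number of constraints with an empty relation, which we keep in a counter. Let $z$ be the decoded assignment, and let $E$ be the counter multiplied by the factor in Property 3. ∎

It remains to prove Lemma 6.2. Write $Q=Q_i$, and call variables of the sorts $Q_1,\dots,Q_{i-1}$ *small*.

### 6.1 Preparing the Instance

**Splitting.** Suppose first that $Q$ has two distinct minimal nontrivial congruences $\theta_1,\theta_2$. Their intersection is the equality relation, so $Q$ embeds into $Q/\theta_1\times Q/\theta_2$. We replace each $Q$-variable by a pair of small variables, and each relation by its image under the embedding.

A pair of values outside the image violates every constraint on that pair, and can be decoded arbitrarily. So the optimum is unchanged, and binarization finishes this case.

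From now on, $Q$ has a unique minimal nontrivial congruence $\mu$. We write $\bar a$ for the class of $a$ in $Q/\mu$. Every automorphism of $Q$ preserves $\mu$, and every non-injective homomorphism from $Q$ factors through $Q/\mu$.

**Attachments.** An *attachment* at a $Q$-variable $x$ is a constraint on $x$ and at most one small variable that has one of the following types.

- *Type $S$*, for a nonempty proper subalgebra $S$ of $Q$: the constraint can hold only if $x\in S$.
- *Type $\circ$*: the constraint depends on $x$ only through $\bar x$.

A *small constraint* is one that contains no $Q$-variable. We regard every constraint with an empty relation as a small constraint. A unary constraint on a $Q$-variable is then small, or is an attachment, or is always true and can be dropped.

Now let $R(x_1,x_2)$ be a nonempty binary constraint that contains a $Q$-variable, and let $S_1,S_2$ be the projections of $R$. If $(a,b),(a',b),(a',b')\in R$, then applying $p$ gives $(a,b')\in R$. So $R$ is a disjoint union of complete bipartite blocks. The blocks form a sort $C$, and there are surjective homomorphisms $f_j:S_j\to C$ with
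$$R=\{(a,b): f_1(a)=f_2(b)\}.$$

If $|C|=|Q|$, then both variables have sort $Q$, and $R$ is the graph of an automorphism. We call such a constraint an *edge*.

Otherwise we introduce a new small variable $y$ of sort $C$, and replace $R$ by the two constraints "$x_j\in S_j$ and $f_j(x_j)=y$". This changes costs by at most a factor of $2$. If $x_j$ has sort $Q$, its new constraint is an attachment. It has type $S_j$ if $S_j\neq Q$. It has type $\circ$ if $S_j=Q$, since then $f_j$ is not injective.

**Sparsifying the Edges.** The edges form a gain graph with $\Pi=\mathrm{Aut}(Q)$. We replace them by the tree sparsifier of Theorem 1.4, whose nodes become $Q$-variables. The sets $\mathrm{Fix}(K)$ are subalgebras, so anchors are valid unary constraints and are treated as above.

Both guarantees of the sparsifier hold for each fixed assignment of layer $0$. The replacement is therefore a reduction, in which we decode by restriction. After each update we pass on the deleted constraints of the sparsifier before the inserted ones. Thus a node never has tree constraints with two different parents or labels.

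The instance now consists of small constraints, attachments, and the tree constraints of a forest of height $h=O(\log^{0.075}N)$.

### 6.2 Eliminating the Forest

We remove the layers $0,1,\dots,h$ in this order. When we reach the layer of a node $x$, the only constraints on $x$ are its attachments and $w_x\ge0$ copies of $x=g_x(p(x))$. We call these the *old constraints* of $x$.

Let $J$ be the set of *items*: the nonempty proper subalgebras of $Q$, together with $\circ$ and $*$. It contains a subalgebra, because singletons are subalgebras. Each item $j$ has a weight $W_j$ and a value $y_j$.

- For a subalgebra $S$, let $W_S$ be the number of attachments of type $S$ at $x$, and let $y_S$ be a new small variable of sort $S$.
- Let $W_\circ$ be the number of attachments of type $\circ$ at $x$, and let $y_\circ$ be a new small variable of sort $Q/\mu$.
- Let $W_*=w_x$. If $w_x>0$, let $y_*$ stand for $g_x(p(x))$.

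A value $a\in Q$ *agrees* with an item $j\ne\circ$ if $a=y_j$, and it agrees with $\circ$ if $\bar a=y_\circ$.

We delete $x$ and replace its old constraints by the following *new constraints*.

1. Each attachment of type $j$ is moved from $x$ to $y_j$.
2. For every two items $j,j'$, we add $\min\{W_j,W_{j'}\}$ copies of a *link*. The link says $y_j=y_{j'}$ if neither item is $\circ$, and it says $\overline{y_j}=y_\circ$ if $j'=\circ$.

A link between $*$ and $S$ is an attachment of type $g_x^{-1}(S)$ at $p(x)$. A link between $*$ and $\circ$ is an attachment of type $\circ$ at $p(x)$. All other new constraints are small. So the instance keeps its form.

**Claim 6.3.** *Fix the values of all other variables. For every value of $x$, there are values of the new variables whose new cost is at most $|J|$ times the old cost. For all values of the new variables, there is a value of $x$ whose old cost is at most $|J|$ times the new cost.*

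*Proof.* Suppose that $x=a$. Set $y_\circ=\bar a$, and set $y_S=a$ whenever $a\in S$. The other new variables get arbitrary values.

If $a$ disagrees with an item $j$, then all $W_j$ old constraints of that item are violated. The item is involved in at most $|J|W_j$ new constraints. For the items that agree with $a$, the moved attachments keep their truth values and the links among them hold. This proves the first statement.

For the second, let $j_0\ne\circ$ be an item of maximum weight among the items other than $\circ$. We break ties in favor of subalgebras, so that $a=y_{j_0}\in Q$ is defined. Whenever the value that we give to $x$ agrees with an item, the old constraints of that item cost the same as its moved attachments. For $*$, they cost nothing.

*Case 1: $\bar a=y_\circ$ or $W_\circ\le W_{j_0}$.* Set $x=a$. If $a$ disagrees with an item $j$, then $W_j\le W_{j_0}$, and all $W_j$ copies of the link between $j_0$ and $j$ are violated. So the old cost is at most the new cost.

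*Case 2: $\bar a\ne y_\circ$ and $W_\circ>W_{j_0}$.* Give $x$ any value in the class $y_\circ$. The $W_{j_0}$ copies of the link between $j_0$ and $\circ$ are violated. The items other than $\circ$ have at most $|J|W_{j_0}$ old constraints in total. So the old cost is at most $|J|$ times the new cost. ∎

*Proof of Lemma 6.2.* Distinct nodes of one layer share no constraint. By Claim 6.3, removing a whole layer therefore loses a factor of at most $|J|$ in each direction.

Inserting or deleting an old constraint changes one weight $W_j$ by one, and hence changes at most $|J|$ new constraints. The number of constraints also grows by a factor of at most $|J|$. Decoding $x$ reads only $y_{j_0}$ and $y_\circ$.

Over all layers, these factors multiply to $|J|^{h+1}=\hat O(1)$. At the end no $Q$-variable remains, so the instance lies in $\mathcal C_{i-1}$. ∎

## 7 Hardness for All Other Languages

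We finally prove Theorem 1.2. We may assume that $\Gamma$ is its own core, so every unary polymorphism is a bijection. Both bounds follow from one lemma.

**Lemma 7.1.** *Suppose that $\Gamma$ has no Pixley polymorphism. Given a bipartite graph with $m$ edges and no isolated vertices, we can build an instance with $O(m)$ constraints that has the following property. For any sets $X$ and $Y$ of left and right vertices, a randomized sequence of $O(|X|+|Y|)$ updates yields an instance that is satisfiable if no edge joins $X$ to $Y$, and is otherwise unsatisfiable with probability at least $1/2$.*

*Proof of Theorem 1.2.* We repeat each query of Lemma 7.1 logarithmically many times, and undo its updates after each repetition. The updates do not depend on the answers of the dynamic algorithm, so we can reduce its error probability by running logarithmically many copies.

For OuMv, we use the bipartite graph of the matrix and the supports of $u$ and $v$. This takes $\tilde O(n^2)$ operations in total.

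For triangle detection, we use the bipartite double cover of the graph. For each vertex, we let $X$ and $Y$ be the two copies of its neighborhood. This takes $\tilde O(m)$ operations in total. ∎

**Gadgets.** The instance contains a *base*. It has a variable $v_a$ for every $a\in A$, and a constraint $R(v_{a_1},\dots,v_{a_k})$ for every tuple $(a_1,\dots,a_k)$ of every relation $R\in\Gamma$. A solution restricts to a unary polymorphism on the base. This is a bijection whose inverse is again a polymorphism. Composing the solution with the inverse, we may assume that $v_a=a$.

To *pin* a variable $x$ to $a$, we add a copy of the base constraints in which $v_a$ is replaced by $x$. The map that sends $a$ to the value of $x$ and fixes all other elements is then a polymorphism. It must be a bijection, so $x=a$. Pinning and unpinning take $O(1)$ updates.

The *indicator* of arity $r$ has one variable for each tuple in $A^r$. Its constraints say that the assignment, read as an $r$-ary operation, preserves each relation of $\Gamma$. We identify the variable $(a,\dots,a)$ with $v_a$. The solutions of the indicator are then exactly the idempotent $r$-ary polymorphisms.

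*Proof of Lemma 7.1.* A *Mal'tsev* operation is one that satisfies $q(x,y,y)=q(y,y,x)=x$. We distinguish two cases.

**Case 1: There is no Mal'tsev polymorphism.** In the ternary indicator, call the variables $(a,b,b)$ *left* and the variables $(b,b,a)$ *right*, for all pairs $a\ne b$. These variables are all distinct. Let $\mathbf a$ and $\mathbf b$ be the tuples, indexed by these pairs, that list the first and the second entry.

The three projections show that the left and right variables can take the values $(\mathbf a,\mathbf b)$, $(\mathbf b,\mathbf b)$ and $(\mathbf b,\mathbf a)$. They cannot take the values $(\mathbf a,\mathbf a)$, since the solution would be a Mal'tsev polymorphism.

Give each vertex of the graph a tuple of variables, pinned to $\mathbf b$. For each edge, add a copy of the indicator whose left and right variables are the tuples of its ends. To answer a query, pin the tuples of $X\cup Y$ to $\mathbf a$ instead. The instance is satisfiable exactly when no edge joins $X$ to $Y$.

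**Case 2: There is a Mal'tsev polymorphism.** Consider the algebra on $A$ whose operations are the idempotent polymorphisms. Its variety is congruence permutable, and hence congruence modular. By Pixley's theorem [Pix63] it is not congruence distributive, so it is not congruence meet-semidistributive.

For a finite idempotent algebra, this implies that some nontrivial quotient of a subalgebra is a reduct of a module [Val09, LVZ09]. So there are a set $B\subseteq A$, a nontrivial abelian group $M$ and a surjection $f:B\to M$ such that
$$R=\{(a,b,c)\in B^3: f(a)+f(b)=f(c)\}$$
is preserved by all idempotent polymorphisms.

Choose $b_0,b_1\in B$ with $f(b_0)=0\ne f(b_1)$. List the tuples of $R$ as the rows of a matrix. Its three columns are variables of the indicator of arity $|R|$. They are distinct and not constant, because $R$ contains $(b_0,b_0,b_0)$, $(b_1,b_0,b_1)$ and $(b_0,b_1,b_1)$. The values that they take in solutions are exactly the tuples of $R$. So we can impose $R$ with $O(1)$ constraints.

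Give each right vertex $j$ a variable $y_j$, pinned to $b_0$. For each left vertex $i$, use a chain of copies of $R$ that starts at $v_{b_0}$ and ends in a variable $x_i$ with
$$f(x_i)=\sum_{j\text{ adjacent to }i}f(y_j).$$

To answer a query, pin each $y_j$ with $j\in Y$ to $b_1$ instead, independently with probability $1/2$. Then impose $R(x_i,v_{b_0},v_{b_0})$ for every $i\in X$. The instance is satisfiable exactly when the sums of all $i\in X$ vanish.

If no edge joins $X$ to $Y$, they always vanish. If $i\in X$ is adjacent to $j\in Y$, then changing the choice for $j$ changes the sum of $i$. That sum is therefore nonzero with probability at least $1/2$. ∎
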